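# Galois and group automorphisms on the characters of quasi-simple groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Malle proved that a cuspidal character of a quasi-simple group $G$ of Lie type has the same stabiliser in $\operatorname{Aut}(G)$ as a semisimple character in its Lusztig series. We extend this comparison to all irreducible characters and to the joint action of group and Galois automorphisms. For spin groups and $E_7$ it requires a quadratic correction, which we compute. This determines the joint action on $\operatorname{Irr}(G)$, and the field of values of every irreducible character, in all types and characteristics.

## 1. Introduction

Let $\mathbf G$ be a simple, simply connected group in characteristic $p$, let $F$ be a Frobenius map for an $\mathbb F_q$-structure, and put $G=\mathbf G^F$. Let $\Delta=H^1(F,Z(\mathbf G))$ be the group of outer diagonal automorphisms and $E$ the group of field and graph automorphisms. Put
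$$\Gamma=E\times\operatorname{Gal}(\mathbb Q^{\rm ab}/\mathbb Q).$$
By Lusztig [Lu88], the $\Delta$-orbits $O\subseteq\operatorname{Irr}(G)$ are labelled by classes of pairs $(s,\lambda)$. Here $O$ lies in the rational series $\mathcal E(G,s)$, and $\lambda$ is a unipotent character of $C^\circ_{\mathbf G^*}(s)^F$. The semisimple characters of $\mathcal E(G,s)$ form the orbit labelled $(s,1)$.

### Previous results

* Malle [Ma17] proved the theorem quoted in the abstract.
* Späth [Sp], completing joint work with Cabanes (see [CS19]), determined the action of $\operatorname{Aut}(G)$ on all of $\operatorname{Irr}(G)$. Galois automorphisms are not covered by her theorem.
* The action of $\Gamma$ on the *set of orbits* is the natural action on the labels $(s,\lambda)$, by Cabanes–Späth [CS13] and Srinivasan–Vinroot [SV].
* The Galois action *inside* orbits is known in type $A$; see Ruhstorfer–Schaeffer Fry–Späth–Taylor [RSST] for the joint action. Schaeffer Fry–Taylor [ST] treated symplectic and special orthogonal groups.
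* Ruhstorfer [Ru] recently showed that, for $\operatorname{Sp}_{2n}(q)$, the irrationality of semisimple characters is the only obstruction to a Galois-equivariant Jordan decomposition. He suggests that a suitably adapted statement should hold in other types.

To my knowledge, the action inside orbits was open in general for the spin groups and for $E_6$, ${}^2E_6$ and $E_7$. We determine it.

### The correction term

Consider a group of type $A$ or $E_6$ over $\mathbb F_q$, and put $\varepsilon=1$ if it is split and $\varepsilon=-1$ otherwise. Call a unipotent character *ramified* in the following cases:

* in type $A$, the 2-core of its partition has size $\equiv2,3\pmod4$;
* in type $E_6$, it is $\phi_{64,4}$ or $\phi_{64,13}$;
* in type ${}^2E_6$, it lies in the Harish-Chandra series of ${}^2A_5$.

Suppose $q$ is odd. In types $B_n$ ($n\ge3$) and $D_n$ ($n\ge5$), let $\delta\in\Delta$ be the class of the generator of $\ker(\operatorname{Spin}\to\operatorname{SO})$. In type $E_7$, let $\delta$ generate $\Delta$. In all other cases put $\delta=1$.

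Define an integer $u(O)$ as follows. If $\delta$ acts trivially on $O$, put $u(O)=1$. Otherwise there are two cases.

**Type $E_7$.** Put $u(O)=\varepsilon q$ if $C^\circ_{\mathbf G^*}(s)$ has type $A_5$, $A_7$ or $E_6$ and $\lambda$ is ramified, with $\varepsilon$ taken for this centraliser. Otherwise put $u(O)=1$.

**Types $B_n,D_n$.** A lift $\dot s$ of $s$ to $\operatorname{Sp}_{2n}$ or $\operatorname{SO}_{2n}$ is conjugate to $-\dot s$. In its connected centraliser, the eigenvalues $\pm\sqrt{-1}$ give a factor $\operatorname{GL}_m$. The eigenvalues $1$ and $-1$ give two factors of the same type $X_l$, where $X=C$ or $D$. Put $u(O)=u_1u_2$, where:

* $u_1=\varepsilon q$ if the component of $\lambda$ on $\operatorname{GL}^\varepsilon_m(q)$ is ramified, and $u_1=1$ otherwise;
* $u_2=-1$ if $F$ interchanges the two factors $X_l$ and the symbol of $\lambda$ on $X_l(q^2)$ has defect $\equiv3,4,5\pmod 8$, and $u_2=1$ otherwise.

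For a Galois automorphism $\sigma$, put $\delta_{O,\sigma}=\delta$ if $\sigma$ moves $\sqrt{u(O)}$, and $\delta_{O,\sigma}=1$ otherwise.

### Results

**Theorem A.** *Let $O\subseteq\mathcal E(G,s)$ be any $\Delta$-orbit, and let $S$ be the set of semisimple characters in $\mathcal E(G,s)$. There is a $\Delta$-equivariant map $\pi:S\to O$ such that*
$$\gamma\,\pi(\rho)=\delta_{O,\sigma}\,\pi(\gamma\rho)$$
*for all $\rho\in S$ and all $\gamma=(\tau,\sigma)$ in the stabiliser $\Gamma_O$.*

For cuspidal $O$ the map $\pi$ is bijective and $E_O=E_S$, so the case $\sigma=1$ is Malle's theorem.

Let $h\in\Delta$ be the class of $\prod_{\alpha>0}\alpha^\vee(-1)$. It is trivial for even $q$. For odd $q$ put $q^*=(-1)^{(q-1)/2}q$. Let $h_\sigma=h$ if $q$ is odd and $\sigma$ moves $\sqrt{q^*}$, and $h_\sigma=1$ otherwise.

**Corollary B.** *There are representatives $\chi_O\in O$ such that*
$$\gamma\chi_O=h_\sigma\,\delta_{O,\sigma}\,\chi_{\gamma O}\qquad\text{for all }O\text{ and all }\gamma=(\tau,\sigma)\in\Gamma .$$
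*Let $\mathbb Q(O)$ be the field of values of the sum of the characters in $O$. For $\chi\in O$,*
$$\mathbb Q(\chi)=\begin{cases}\mathbb Q(O)\big(\sqrt{q^*u(O)}\big)&\text{if }h\chi\ne\chi,\\ \mathbb Q(O)\big(\sqrt{u(O)}\big)&\text{if }h\chi=\chi.\end{cases}$$

The correction is needed even for cuspidal characters. For odd $q$, take the series of $\operatorname{Spin}_7(q)$ with centraliser of type $\operatorname{GU}_3(q).2$. Its semisimple characters are rational, but its cuspidal characters have field $\mathbb Q(\sqrt{-q})$. For $\operatorname{Spin}_9(q)$ and $C_2(q^2).2$, the two fields are $\mathbb Q$ and $\mathbb Q(i)$. So the literal Galois analogue of Malle's theorem is false, and spin groups have obstructions that are absent in type $C$.

**Sources of the methods.** Linking characters by Lusztig induction and by Brauer trees is Malle's idea [Ma17]. Odd multiplicities were used for rationality questions in [Lu02]. Section 4 is inspired by [BDR] and [DuM], and the use of Shintani descent by [CS19]. Correcting Galois automorphisms by diagonal ones appears in [RSST, Ru].

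## 2. Preliminaries

There is nothing to prove if $\Delta=1$. We therefore assume that $\mathbf G$ has type $A$ or $E_6$, or has type $B,C,D$ or $E_7$ with $q$ odd. We regard $B_2$ as $C_2$ and $D_3$ as $A_3$ when naming the type of $\mathbf G$.

Fix a maximally split torus $\mathbf T_0$ and the regular embedding $\tilde{\mathbf G}=(\mathbf G\times\mathbf T_0)/Z(\mathbf G)$. We regard $E$ as a group of abstract automorphisms of $\tilde{\mathbf G}$ commuting with $F$. For a Levi subgroup $\mathbf L$ put $\tilde{\mathbf L}=\mathbf LZ(\tilde{\mathbf G})$. Non-bold letters denote $F$-fixed points, so $\tilde L/L=\tilde G/G$.

### 2.1. Quoted results

We use standard Deligne–Lusztig theory and the combinatorics of symbols as in [GM, Bo06], in particular the following.

**(F1)** Restriction from $\tilde L$ to $[\mathbf L,\mathbf L]^F$ is multiplicity-free [Lu88]. Hence, if $\tilde\chi\in\operatorname{Irr}(\tilde G)$ lies over $\chi$, then
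$$\Lambda(\chi):=\{\zeta\in\operatorname{Irr}(\tilde G/G):\zeta\tilde\chi=\tilde\chi\}=\operatorname{Irr}(\Delta/\Delta_\chi).$$

**(F2)** Lusztig induction is independent of the parabolic subgroup, unless possibly $q=2$ and there is a component ${}^2E_6$, $E_7$ or $E_8$ [BM].

**(F3)** For groups with connected centre, the Jordan decomposition $\lambda\mapsto\tilde\chi_\lambda$ of [DM] commutes up to sign with Lusztig induction from $\tilde{\mathbf L}$ in three situations: on uniform characters, when $C(\tilde s)\subseteq\tilde{\mathbf L}^*$, and in classical types [GM, §4.7]. Unipotent characters of classical groups and of ${}^3D_4$ are determined by their multiplicities in Deligne–Lusztig characters [DM].

**(F4)** If $C(\tilde s)\subseteq\tilde{\mathbf L}^*$, the $\mathcal E(\tilde L,\tilde s)$-part of the cohomology defining Lusztig induction is concentrated in the middle degree. It induces a bijection of Lusztig series [BR].

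**(F5)** Let $\mu$ be a unipotent character of an adjoint group of type $A_{m-1}$ ($m\geq3$) or $E_6$, with $q$ odd. It extends to the extension of that group by all field and graph automorphisms [Ma08, Sp]. An extension $\hat\mu$ to the extension by the graph automorphism of order 2 has field $\mathbb Q(\sqrt{\varepsilon q})$ if $\mu$ is ramified, and field $\mathbb Q(\mu)$ otherwise [DuM].

### 2.2. Symmetries of a series

Let $X$ be the character group of $\tilde{\mathbf T}_0$ and $W$ the Weyl group, and let $F$ act on $X$ as $q\varphi_0$. We identify $X_{\mathbb R}$ with its dual by an invariant inner product. Classes of pairs $(\tilde{\mathbf T},\theta)$ correspond to $W$-classes of pairs
$$(\phi,t)\in W\varphi_0\times\big(X\otimes(\mathbb Q/\mathbb Z)_{p'}\big),\qquad q\phi(t)=t.$$
An $F$-stable Levi subgroup, or a parabolic subgroup, containing $\tilde{\mathbf T}$ is recorded by adding its set of roots to the pair.

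Fix a series $\mathcal E(\tilde G,\tilde s)$ over $\mathcal E(G,s)$. Let $J$ be a base of the root system of $\mathbf H=C(\tilde s)$. The stabiliser of $\tilde s$ in $W$ is $W_J$. There is a unique $\varphi\in W\varphi_0$ with $q\varphi(\tilde s)=\tilde s$ and $\varphi J=J$.

The group $\tilde\Gamma=\operatorname{Irr}(\tilde G/G)\rtimes\Gamma$ acts on $\operatorname{Irr}(\tilde G)$. An element $\tilde\gamma$ acts on pairs by
$$(\phi,t)\mapsto(\tau_0\phi\tau_0^{-1},\,c\tau_0t+z),$$
with $\tau_0$ a diagram automorphism, $c$ a unit and $z$ central. If $\tilde\gamma$ stabilises the series, there is a unique $g\in W\tau_0$ with $cg\tilde s+z=\tilde s$ and $gJ=J$. By uniqueness, $\tilde\gamma\mapsto g$ is a homomorphism and $g$ commutes with $\varphi$. By (F3), $\tilde\gamma\tilde\chi_\lambda=\tilde\chi_{g\lambda}$ whenever $J$ has no exceptional component or $\lambda=1$.

For $\zeta\in\Lambda(\chi)$ we write $a$ for the corresponding element. It has the same order as $\zeta$ and lies in
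$$A(s)=\{b\in W:bs=s,\ bJ=J\}.$$
If $\xi$ is a rational weight lifting $s$, then $b\mapsto\zeta_b=(b-1)\xi|_{Z(\mathbf G)}$ embeds $A(s)$ in $\operatorname{Irr}(Z(\mathbf G))$, and $\langle\zeta_a\rangle=\langle\zeta\rangle$. The rational series in the geometric series of $s$ are obtained by replacing $\varphi$ by $b\varphi$, with $b\in A(s)$. This multiplies the central character by $\zeta_b|_{Z(\mathbf G)^F}$. See [Bo06] for these facts.

### 2.3. The main proposition

Let $\chi\in O$ and $\zeta\in\Lambda(\chi)$. Let $\gamma=(\tau,\sigma)\in\Gamma_O$, with $\tau$ fixing $\zeta$, and let $\sigma$ raise roots of unity to the $k$-th power. Write $\gamma\chi=x\chi$ with $x\in\tilde G$, and define
$$c(\gamma,\chi)=\zeta(x),\qquad e(\gamma,\chi)=c(\gamma,\chi)/c(\gamma,\rho)\quad(\rho\in S).$$
These numbers depend only on the orbits and are multiplicative in $\gamma$. Composing $\gamma$ with an inner or diagonal automorphism does not change $e$. We use the same definitions in Levi subgroups.

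The linear extension of $\gamma$ to class functions is $(\gamma f)(y)=f(\tau^{-1}(y)^k)$. Say that $f$ has *weight* $\zeta$ if $xf=\zeta(x)f$ for all $x\in\tilde G$. The span of $O$ contains a unique line $\mathbb Cf_\chi$ of weight $\zeta$, and $\gamma$ acts on it by $c(\gamma,\chi)$.

**Proposition 2.1.** *If $\mathbf G$ is not of type $A$, then $e(\gamma,\chi)=\zeta(\delta_{O,\sigma})$.*

*Deduction of Theorem A outside type $A$.* Put $\bar\Delta=\Delta/\Delta_\chi$. The $\Delta$-maps $S\to O$ form a $\bar\Delta$-torsor, on which $\Gamma_O$ acts by $\pi\mapsto\delta_{O,\sigma}\gamma\pi\gamma^{-1}$. We need a fixed point.

Suppose $\gamma$ moves a given point by $b\in\bar\Delta$. The proposition says that every $\tau$-invariant character of $\bar\Delta$ kills $b$. So $b\in[\bar\Delta,\tau]$, and $\gamma$ has a fixed point.

In particular, elements acting trivially on $\bar\Delta$ act trivially on the torsor. As $|\bar\Delta|\le4$, the action factors through a subgroup of $\operatorname{Aut}(\bar\Delta)\le\mathfrak S_3$. Each Sylow subgroup is cyclic, and so has a fixed point. Hence the class of the torsor in $H^1$ vanishes. ∎

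From now on $\zeta\neq1$ has order a power of a prime $r$. This is automatic outside type $A$. We lift $\gamma$ to $\tilde\gamma\in\tilde\Gamma$ fixing $\tilde\chi=\tilde\chi_\lambda$. Since $\tilde\gamma\zeta\tilde\gamma^{-1}=\zeta^k$, we have
$$gag^{-1}=a^k.\tag{1}$$

## 3. Multiplicities prime to $r$

**Lemma 3.1.** *Let $\mathbf L$ be an $F$-stable Levi complement of a parabolic subgroup $\mathbf P$. Suppose that $\tilde\psi\in\operatorname{Irr}(\tilde L)$ and $\tilde\chi$ are fixed by $\zeta$, and that $\langle R_{\tilde L}^{\tilde G}\tilde\psi,\tilde\chi\rangle$ is prime to $r$. Let $O_\psi$ be the set of constituents of $\tilde\psi|_L$. Then there is an $\tilde L$-equivariant bijection*
$$O_\psi/\ker\zeta\longrightarrow O/\ker\zeta$$
*commuting with every element of $G\rtimes\tilde\Gamma$ that stabilises $\langle\zeta\rangle$, $\mathbf L$, $\tilde\psi$, $\tilde\chi$ and, in type $E_6$, also $\mathbf P$.*

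*Proof.* Put $G_\zeta=\ker\zeta$, $L_\zeta=\tilde L\cap G_\zeta$ and $C=\tilde G/G_\zeta$. Let $\mathbf A=\tilde{\mathbf G}/\mathbf G$ and $B=G_\zeta/G$. The Lang map induces an isogeny $\mathbf A/B\to\mathbf A$, which maps $(\mathbf A/B)^F$ onto $B$. Pulling $\tilde{\mathbf G}$ back along it gives a connected reductive group whose rational points map onto $G_\zeta$ with central kernel. So there is a Lusztig induction $R$ from $L_\zeta$ to $G_\zeta$. It satisfies (F2) and commutes with restriction from $\tilde L$ and $\tilde G$.

The constituents $x$ of $\tilde\psi|_{L_\zeta}$ form a $C$-torsor, as do the constituents $y$ of $\tilde\chi|_{G_\zeta}$. These torsors are canonically the two sets in the statement. The integers $n(x,y)=\langle Rx,y\rangle$ are invariant under $C$ and under the symmetries listed. By Frobenius reciprocity,
$$\sum_y n(x,y)=\sum_x n(x,y)=\langle R_{\tilde L}^{\tilde G}\tilde\psi,\tilde\chi\rangle .$$
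This is prime to $|C|$. So for each $x$ there is a unique $y_0$ with $\prod_y(y/y_0)^{n(x,y)}=1$ in $C$. The map $x\mapsto y_0$ has the required properties. ∎

A *datum* is a triple $(I,w,\lambda_1)$ as follows. The subset $I\subseteq J$ and the element $w\in W_J$ are $a$-invariant, and $w\varphi(I)=I$. The character $\lambda_1$ is an $a$-invariant unipotent character of the Levi subgroup $H_I$ of type $(I,w\varphi)$.

The *multiplicity* of the datum is $\langle R_{H_I}^H\lambda_1,\lambda\rangle$. The datum is *invariant* if the elements $g$ under consideration stabilise the $C_{W_J}(a)$-class of $(I,w\varphi,\lambda_1)$.

Given a datum, put
$$V_1=\{v\in X_{\mathbb R}:av=v,\ v\perp I\}.$$
The roots orthogonal to $V_1$, together with $w\varphi$, define an $F$-stable Levi subgroup $\mathbf L$. We have $a\in W_{\mathbf L}$, since $a$ fixes $V_1$ pointwise. We have $C_{\tilde{\mathbf L}^*}(\tilde s)=\mathbf H_I$, since $V_1$ contains the sum of the fundamental weights of $J$ indexed by $J\setminus I$. So the character $\tilde\psi\in\mathcal E(\tilde L,\tilde s)$ labelled $\lambda_1$ is fixed by $\zeta$. If the datum is invariant, then $\tilde\gamma$ stabilises the $G$-class of $(\mathbf L,\tilde\psi)$, because $g$ normalises $\langle a\rangle$.

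Lemma 3.1 also applies to the semisimple characters of $\tilde L$ and $\tilde G$, since $\langle R_{H_I}^H1,1\rangle=1$. For an invariant datum with multiplicity prime to $r$, to which (F3) applies, we conclude:
$$e(\gamma,\chi)=e(\gamma,\psi),\quad\text{and this equals }1\text{ if }\lambda_1=1.\tag{2}$$

**Lemma 3.2.** *Let $\lambda_0$ be a unipotent character of a group $H_0$ of type $B_n$, $C_n$, $D_n$ or ${}^2D_n$, allowing $D_2$ and $D_3$. There is a Levi type $(I,w)$ with $\langle R_{H_I}^{H_0}1,\lambda_0\rangle$ odd. In type $D$ it can be chosen fixed by the graph automorphism of order 2 whenever $\lambda_0$ is. For principal series characters one can take $w=1$.*

*Proof.* Write $s_\alpha$ and $h_\nu$ for Schur and complete symmetric functions. Leading monomials show that $\langle s_\alpha s_\beta,h_{\alpha+\beta}\rangle=1$.

*Non-zero defect $d+1$.* Then $\lambda_0$ lies in the Harish-Chandra series of a cuspidal character $\lambda_c$ of rank $n_0$. It is labelled by a bipartition $(\alpha,\beta)$ of $n-n_0$. Put $\nu=\alpha+\beta$. By the comparison theorem, $\lambda_0$ occurs once in the Harish-Chandra induction of $1\otimes\lambda_c$ from
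$$\textstyle\prod_i\operatorname{GL}_{\nu_i}\times(\text{the classical factor of rank }n_0).\tag{3}$$

The symbol of $\lambda_c$ is $(\{0,\dots,d\},\emptyset)$. For $d\geq1$ it has a unique $d$-cohook, whose removal gives the cuspidal symbol of defect $d-1$. By Asai's formula [GM, §4.6], $\lambda_c$ therefore has multiplicity $\pm1$ in the Deligne–Lusztig character with negative cycles of lengths $d,d-2,\dots$. Replace the last factor of (3) by this torus.

In type $D$ the shortest cycle has length 1, and we put it on the last coordinate. The graph automorphism is the sign change of that coordinate, so it fixes $(I,w)$.

*Defect zero, label $\{\alpha,\beta\}$ with $\alpha\ne\beta$.* Use the graph-stable parabolic subgroups $\mathfrak S_\nu\times W(D_j)$ with $j\ge1$. The multiplicities are
$$\big\langle(h_j^\perp s_\alpha)s_\beta+s_\alpha(h_j^\perp s_\beta),\,h_\nu\big\rangle .$$
If all were even, then $s_\alpha(\mathbf x,t)s_\beta(\mathbf x)=s_\alpha(\mathbf x)s_\beta(\mathbf x,t)$ over $\mathbb F_2$. So $s_\alpha/s_\beta$ would be unchanged by adding a variable. For two sets $\mathbf x,\mathbf y$ of $n$ variables, its values at $\mathbf x$, at $(\mathbf x,\mathbf y)$ and at $\mathbf y$ would then agree. This forces $\alpha=\beta$, a contradiction.

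*Defect zero, label $\{\alpha,\alpha\}^\pm$.* The two multiplicities for $\mathfrak S_{2\alpha}$ sum to $\langle s_\alpha^2,h_{2\alpha}\rangle=1$. Use this subgroup or its image under the graph automorphism. ∎

We divide $J$ into *factors*. These are its irreducible components, except that in types $B,C,D$ the part belonging to each of the eigenvalues $1$ and $-1$ is kept whole. Data can be chosen separately on each $\langle a,\varphi\rangle$-orbit $\Omega$ of factors, and multiplicities multiply. For invariance, it suffices to choose a class invariant under the stabiliser of $\Omega$ and transport it to the conjugates of $\Omega$.

**Lemma 3.3.** *There is an invariant datum on $\Omega$, with $\lambda_1=1$ and multiplicity prime to $r$, in each of the following cases.*

1. *$\lambda$ is trivial on $\Omega$.*
2. *The factors have type $A$, and the stabiliser in $\langle a\rangle$ of a factor acts trivially on it.*
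3. *$r=2$, and $\Omega$ consists of at most two factors of type $B$, $C$ or $D$. They are not interchanged by both $a$ and $\varphi$, and no triality is induced on them.*

*In cases 1 and 2 one can take $I=\emptyset$.*

*Proof.* In case 1 take $I=\emptyset$ and $w=1$.

In case 2, let $J_0\in\Omega$ carry the partition $\mu$ of $m$. Let $f\ge1$ be minimal such that $\varphi^fJ_0=a^jJ_0$ for some $j$. Then $C_{W_\Omega}(a)\cong\mathfrak S_m^f$, with the factors permuted cyclically by $\varphi$. Choose $w$ so that $a^{-j}(w\varphi)^f$ acts on the span of $J_0$ as $\pm x$, where the cycle lengths of $x\in\mathfrak S_m$ are the diagonal hook lengths of $\mu$. This condition determines a unique class, which is therefore invariant.

The Murnaghan–Nakayama rule gives $\chi^\mu(x)=\pm1$. The first return of $w\varphi$ to this factor is $\pm x^t$, where $t$ is the length of the $\langle a^j\rangle$-orbit of $J_0$, a power of $r$. Up to sign, the multiplicity is a power of $\chi^\mu(x^t)$. Finally, $\chi^\mu(x^t)\equiv\chi^\mu(x)^t\not\equiv0\pmod r$.

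In case 3, take $(I_0,w_0)$ on one factor $J_0$ from Lemma 3.2, for the first return of $\varphi$. If $a$ interchanges two factors, use $(I_0\cup aI_0,\,w_0\cdot aw_0a^{-1})$. If $\varphi$ does, use $(I_0\cup\varphi I_0,\,w_0)$. The multiplicity is odd.

Both $a$ and $\varphi$ stabilise the class of any datum. After multiplying by one of them, a symmetry of $\Omega$ stabilises $J_0$. It fixes $\lambda$, so it fixes $(I_0,w_0)$ by Lemma 3.2, and hence it fixes the datum. ∎

*Proof of Theorem A in type $A$.* Let $\zeta$ generate the Sylow $r$-subgroup of the cyclic group $\Lambda(\chi)$. The whole stabiliser of $\tilde\chi$ in $\tilde\Gamma$ normalises $\langle\zeta\rangle$. Case 2 of Lemma 3.3 applies to every factor and gives a datum invariant under this stabiliser. Two applications of Lemma 3.1 give a bijection $S/\ker\zeta\to O/\ker\zeta$ equivariant under $\Delta$ and $\Gamma_O$. Since $O$ is the product of these quotients as $r$ varies, we obtain $\pi$. ∎

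## 4. Factors on which $a$ acts by a graph automorphism

Let $q$ be odd and let $\mathbf K$ be an $F$-stable Levi subgroup of $\mathbf G$, possibly $\mathbf G$ itself. We use the notation of §2 for $\mathbf K$.

**Lemma 4.1.** *Let $\mathbf M$ be a Levi subgroup of corank one in $\mathbf K$ whose dual root system contains $J$ and is stable under $\varphi,a,g$. Suppose that a component $J_1$ of $J$, of type $A$ or $E_6$, is the base of a component of that root system. Suppose that $J_1$ is stable under $\varphi,a,g$, and that $a$ acts non-trivially on it.*

*Write $\lambda=\mu\otimes\lambda'$ with $\mu$ on $J_1$, and let $\chi^\circ$ have label $1\otimes\lambda'$. Put $u_1=\varepsilon q$ if $\mu$ is ramified and $u_1=1$ otherwise. Then*
$$e(\gamma,\chi)=\frac{\sigma(\sqrt{u_1})}{\sqrt{u_1}}\;e(\gamma,\chi^\circ).$$

*Proof.* Since $a\notin W_{\mathbf M}$, the group $N=N_{\mathbf K}(\mathbf M)^F$ contains $M$ with index 2. Elements of $N\setminus M$ interchange the two parabolic subgroups $\mathbf{MU}$ and $\mathbf{MU}^-$. After composing with an inner automorphism, we may assume that $\tau$ stabilises $\mathbf M$, $\mathbf U$ and the simple factor $\mathbf M_1$ belonging to $J_1$.

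Let $V$ be the $\mathcal E(M,s)$-part of the $(K,M)$-bimodule defining $R_M^K$. It lies in a single degree by (F4).

*Step 1: extending $V$ to a $(K,N)$-bimodule.* We define operators $D_y$ for $y\in N\setminus M$. They will satisfy $D_yD_{y'}=\kappa\,yy'$ on $V$, for a constant $\kappa\in\mathbb Q^\times$.

Suppose $F\mathbf U=\mathbf U$. Let $e_U$ be the averaging idempotent of $U$, and let $D_y$ be right multiplication by $ye_U$ on $\mathbb CKe_U$. Then $D_yD_{y'}=e_Ue_{U^-}e_U\,yy'$. For $\tilde\psi\in\mathcal E(\tilde M,\tilde s)$, the element $e_Ue_{U^-}e_U$ acts by a scalar on the irreducible module $R_{\tilde M}^{\tilde K}\tilde\psi$. Comparing traces in the regular representation, this scalar is the ratio of the coefficients of $1$ in $e_Ue_{U^-}e_{\tilde\psi}$ and $e_Ue_{\tilde\psi}$. So it equals $\kappa=|U|^{-1}$.

Suppose $F\mathbf U=\mathbf U^-$. On the variety $Y=\{x\mathbf U:x^{-1}F(x)\in\mathbf{UU}^-\}$ put $D_y(x\mathbf U)=F(x)y\mathbf U$, and let it act on the dual of $H_c^*(Y)$. Then $D_yD_{y'}=F^2yy'$. The corresponding variety for $\tilde{\mathbf K}$ is $\{x:x^{-1}F(x)\in\mathbf U^-\}$.

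Let $t\in\tilde M$, and write $v=x^{-1}F(x)$. The point $x\mathbf U$ is fixed by $F^2t$ exactly when $vF(v)t\in\mathbf U$, that is, when $v=t=1$. Thus $F^2t$ has $|\tilde K|$ fixed points if $t=1$, and none otherwise. By the trace formula, $F^2$ has trace $(-1)^{\dim Y}|\tilde K:\tilde M|\tilde\psi(1)$ on the irreducible module $\pm R_{\tilde M}^{\tilde K}\tilde\psi$. That module has dimension $|\tilde K:\tilde M|_{p'}\tilde\psi(1)$. So $F^2$ acts on it as $\kappa=(-1)^{\dim Y}|K:M|_p$.

In both cases $\kappa$ is independent of $\tilde\psi$, and we let $y$ act on $V$ as $D_y/\sqrt\kappa$. Let $\Xi=V\otimes_N-$. By transport of structure, $\Xi$ commutes with $\tilde M$ and $\tau$. The traces of $xD_y$, for $x\in K$, on the whole virtual bimodule are rational; in the second case they are numbers of fixed points of Frobenius maps. Hence, for class functions $f$ supported on $N\setminus M$,
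$$\gamma\,\Xi(f)=\frac{\sigma(\sqrt\kappa)}{\sqrt\kappa}\,\Xi(\gamma f).\tag{4}$$

*Step 2: weight vectors.* Let $\tilde\chi=\pm R_{\tilde M}^{\tilde K}\tilde\psi$ and $y\in N\setminus M$. The characters ${}^y\tilde\psi$ and $\zeta^{\pm1}\tilde\psi$ lie in the same series and have the same Lusztig induction. So they are equal, by (F4). Since $a\notin W_{\mathbf M}$, the character $\zeta$ does not stabilise $\mathcal E(\tilde M,\tilde s)$. Therefore $\operatorname{Ind}_{\tilde M}^{\tilde MN}\tilde\psi$ is irreducible and fixed by $\zeta$.

The constituents $\eta$ of its restriction to $N$ form one $\tilde M$-orbit. The functor $\Xi$ sends this restriction to the multiplicity-free character $\tilde\chi|_K$. So the restriction is multiplicity-free, and the $\Xi(\eta)$ are non-zero and pairwise disjoint.

Consequently the span of this orbit has a vector $f_\eta\neq0$ of weight $\zeta$, and $\Xi(f_\eta)$ is a non-zero multiple of $f_\chi$. The span of $\mathcal E(M,s)$ has no non-zero vector of weight $\zeta$, so $f_\eta$ vanishes on $M$. The same construction for $\chi^\circ$ gives $f_{\eta^\circ}$.

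*Step 3: comparison.* Inflate $\mu$ from the adjoint group of $\mathbf M_1$. Then $\tilde\psi=\mu\tilde\psi^\circ$, and $\gamma$ fixes $\mu$. The group $\tilde MN$ maps to the extension of this adjoint group by its graph automorphism, so we can inflate $\hat\mu$ too. Up to a scalar, $f_\eta=\hat\mu f_{\eta^\circ}$.

By (F5), and since the group of field and graph automorphisms of $\mathbf M_1$ is abelian, $\tau$ fixes $\hat\mu$. Also by (F5), $\sigma$ multiplies $\hat\mu|_{N\setminus M}$ by $\sigma(\sqrt{u_1})/\sqrt{u_1}$. Apply (4) to $f_\eta$ and $f_{\eta^\circ}$. The factor involving $\kappa$ cancels in the ratio of the eigenvalues, which proves the lemma. ∎

## 5. Proof of Proposition 2.1, except for one case

In types $E_6$ and $E_7$ we may take $J$ to be a proper subset of the extended Dynkin diagram, with $a$ acting by a non-trivial element of the fundamental group [Bo05].

### Type $E_6$

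Here $r=3$ and $a$ rotates the three arms of the diagram. So $J$ has type $\emptyset$, $A_1$, $A_1^3$, $A_1^4$, $A_2^3$ or $D_4$. Take $I=\emptyset$, and take for $w$ either $1$ or the longest element $w_J$.

For $w=1$, every $a$-stable $\lambda$ has multiplicity a power of 2, with the following exceptions. For these, $w=w_J$ works.

| Character | Multiplicity for $w_J$ |
|---|---|
| cuspidal of ${}^2A_2$ | $\pm2$ for each $F$-orbit of factors |
| principal series of $D_4$, Weyl group character of degree 6 | $\pm2$ |
| cuspidal of $D_4$ | $\pm8$ |
| either cuspidal character of ${}^3D_4$ | $\pm2$ |

Both choices of $w$ commute with $g$. In constructing $\mathbf L$, replace $V_1$ by the fixed space of $\langle a,g\rangle$. This space is $w\varphi$-stable and still contains the sum of the fundamental weights of $J$. A generic vector in it defines a parabolic subgroup whose roots are $g$-stable. So Lemma 3.1 applies, and (2) gives $e=1$.

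### Type $E_7$

Here $r=2$ and $a$ reflects the diagram. Components that are moved, or fixed pointwise, have type $A$. At most one component is stable with non-trivial action, and it has type $A_3=D_3$, $D_4$, $A_5$, $A_7$ or $E_6$. In the last three cases it is all of $J$. Outside these three cases, Lemma 3.3 and (2) give $e=1$.

If $J=E_6$, apply Lemma 4.1 with $\mathbf K=\mathbf G$ and $\mathbf M$ of type $E_6$.

If $J=A_5$, use the datum $(J,1,\lambda)$. If $J=A_7$, the partition of $\lambda$ has a 2-hook, since 8 is not triangular. Let $I$ be the middle $A_5$, and let $\lambda_1$ be obtained by removing a 2-hook. Take $w=(1\,8)$ in the split case and $w=1$ in the unitary case. This datum is invariant, has multiplicity $\pm1$, and preserves $\varepsilon$ and the 2-core.

In both cases $I$ generates a parabolic subsystem $A_5$ of $E_7$. Modulo central directions, the fixed space of $a$ has dimension 4, and $a$ has three orbits on $I$. So $\mathbf L$ has semisimple rank at most 6. It has rank exactly 6, since $a\in W_{\mathbf L}\setminus W_I$. Now (2), followed by Lemma 4.1 with $\mathbf K=\mathbf L$ and $\mathbf M$ of type $A_5$, gives the required value.

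### Types $B$, $C$, $D$

We use the standard coordinates. In type $D_4$ we choose them so that $\zeta$ is the central character of the vector representation. Then $a,\varphi,g$ are signed permutations in all cases. In type $C$ put $\dot s=s$.

If $\zeta(\delta)=1$, then $a\dot s=\dot s$. So $a$ acts trivially on the general linear factors and stabilises each remaining factor. Lemma 3.3 and (2) give $e=1$.

If $\zeta(\delta)=-1$, then $a\dot s=-\dot s$. In this case:

* $a$ interchanges the two factors $X_l$;
* $a$ acts on the coordinates of $\operatorname{GL}_m$ by $v_j\mapsto-v_{m+1-j}$;
* $a$ interchanges the other general linear factors in pairs, and $a^2$ is trivial on them.

In particular $n-m$ is even. If $m\ge3$, Lemma 4.1 therefore applies to the maximal Levi subgroup with dual of type $\operatorname{GL}_m\times X_{n-m}$. It accounts for $u_1$ and allows us to assume that $\lambda$ is trivial on $\operatorname{GL}_m$. Cases 1 and 2 of Lemma 3.3 then cover all general linear factors.

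If $\varphi$ does not interchange the factors $X_l$, case 3 covers them. Then $e=1$, in agreement with $u_2=1$. It remains to prove the following.

**Proposition 5.1.** *In this reduced situation, suppose that both $a$ and $\varphi$ interchange the factors $X_l$. Then $e(\gamma,\chi)=\sigma(\sqrt{u_2})/\sqrt{u_2}$.*

## 6. Proof of Proposition 5.1

We argue by induction on the defect of the symbol of $\lambda$ on $X_l(q^2)$.

### 6.1. Reduction to a cuspidal label

If the defect is at most 2, take $I_0$ from Lemma 3.2 and use $(I_0\cup aI_0,1,1)$ on the factors $X_l$. Every symmetry stabilising the first factor and $\lambda$ fixes $I_0$. This includes $a^2$ and $a^{-1}\varphi$. So we have an invariant datum, and (2) gives $e=1$.

Suppose the defect is $d+1\ge3$. Use instead the graph-stable set $I_0$ given by (3), with $w=1$ and $\lambda_1=1\otimes\lambda_c$. On the general linear factors use Lemma 3.3. By (2) we may pass to $\psi\in\operatorname{Irr}(L)$.

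The coordinates vanishing on $V_1$ are those of $X_{n_0}\times X_{n_0}$, together with the middle coordinate of $\operatorname{GL}_m$ if $m$ is odd. Hence $[\mathbf L,\mathbf L]=\mathbf L_1\times\mathbf L_2$, where $\mathbf L_1$ is the spin group on these coordinates and $\mathbf L_2$ has only factors of type $A$.

The orbit of characters of $L_1\times L_2$ below $\tilde\psi$ is a product $O_1\times O_2$, and $O_2$ consists of semisimple characters. The orbit below the semisimple character of $\tilde L$ has the same second factor. By (F1), $c(\gamma,\psi)$ can be computed on $O_1\times O_2$, where it is the product of the two corresponding numbers. The contribution of $O_2$ cancels in $e$. We may thus replace $\mathbf G$ by $\mathbf L_1$.

We now have $n=2l+m$ with $m\le1$, and $\lambda$ is cuspidal of defect $d+1$. Note that $\dot s^4=1$ and that $s$ is geometrically conjugate to $s^{-1}$.

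### 6.2. The case $k\equiv1\pmod4$

For $y\in G$ and $c\in C_{\mathbf G}(y)$, put $y_c=xyx^{-1}$, where $x^{-1}F(x)=c$. Its $G$-class depends only on the $F$-class of $c$ in the component group of $C_{\mathbf G}(y)$. The Shintani twist $\operatorname{Sh}(y)=y_y$ permutes the classes of $G$ and commutes with $\tilde G$ and $E$. We need the following form of a known property.

**Lemma 6.1.** *If $s$ is geometrically conjugate to $s^{-1}$, then $f\mapsto f\circ\operatorname{Sh}$ preserves the span of the geometric series of $s$.*

*Proof.* Let $\chi'$ lie in this series. The function $\chi'\circ\operatorname{Sh}$ is the trace function of the local system $\mathcal F$ attached to $\chi'$, or to its dual, by the Lang covering $\mathcal L:\mathbf G\to\mathbf G$.

Let $(\mathbf T,\theta)$ lie outside the series. By [Lu90, Sh], $\pm R_T^G\theta$ is the trace function of the complex $\mathcal K$ induced from the Kummer system $\mathcal S_\theta$. It suffices to show that $\mathcal F*\mathcal K=0$. Indeed, then $(\chi'\circ\operatorname{Sh})*R_T^G\theta=0$, so $\chi'\circ\operatorname{Sh}$ is orthogonal to every constituent of $R_T^G\theta$.

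Fibre a stalk of this convolution over the flag variety. We must show that $H_c^*(y\mathbf B,\mathcal F\otimes\mathcal S_\theta^{-1})=0$ for each coset of a Borel subgroup. The maps $y\mapsto x^{-1}yF(x)$ preserve $\mathcal F$. So we may assume that the coset is $\dot w\mathbf B_0$, where $\mathbf B_0=\mathbf T_0\mathbf U_0$ is $F$-stable. Now
$$\mathcal L^{-1}(\dot w\mathbf B_0)=\big(\mathcal L^{-1}(\dot w\mathbf U_0)\times\mathbf T_0\big)/T_w ,$$
where $T_w$ is the finite torus attached to $w$.

By the Künneth formula, its cohomology with coefficients in $\mathcal S_\theta^{-1}$ vanishes unless the pullback of $\mathcal S_\theta$ to $\mathbf T_0$ is trivial. In that case it involves only the $\theta'$-part of $H_c^*(\mathcal L^{-1}(\dot w\mathbf U_0))$, for a character $\theta'$ geometrically conjugate to $\theta^{\pm1}$. By Deligne–Lusztig disjointness, this part contains neither $\chi'$ nor its dual. ∎

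Component groups of centralisers in $\operatorname{SO}$ are elementary abelian 2-groups, as $p$ is odd. So $y^4\in C^\circ_{\mathbf G}(y)$ for every $y\in G$. For $k\equiv1\pmod4$ we get $\operatorname{Sh}(y^k)=(y_{y^k})^k=\operatorname{Sh}(y)^k$ on classes. Thus $\operatorname{Sh}$ commutes with $\gamma$.

The map $F$ fixes the kernel of $\operatorname{Spin}\to\operatorname{SO}$, and it fixes the character $\zeta$, which is non-trivial on this kernel. So $F$ is trivial on $Z=Z(\mathbf G)$. For $z\in Z$, the class $\operatorname{Sh}(zy)$ is $z$ times the image of $\operatorname{Sh}(y)$ under the diagonal automorphism attached to $z$. Hence, if $f$ has weight $\zeta$ and central character $\omega$, then $f\circ\operatorname{Sh}$ has weight $\zeta$ and central character $\omega\zeta^{\pm1}$, with a fixed sign.

By Lemma 6.1 and §2.2, both $f_\chi\circ\operatorname{Sh}$ and $f_\rho\circ\operatorname{Sh}$ lie in the span of one rational series $\mathcal E(G,s')$, whose Frobenius is $a^{\pm1}\varphi$. This series is $\gamma$-stable, since these functions are eigenvectors of $\gamma$. Its Frobenius does not interchange the factors $X_l$.

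An $a$-stable label in $\mathcal E(G,s')$ has the same symbol on both factors, and that symbol determines its $\Delta$-orbit. (For a degenerate symbol, the two possible labels are interchanged by the element of $A(s)$ acting as the graph automorphism on both factors.) So $\gamma$ stabilises every such orbit.

By the case settled in §5, $\gamma$ acts by a single scalar on the weight-$\zeta$ part of the span of $\mathcal E(G,s')$. Therefore $c(\gamma,\chi)=c(\gamma,\rho)$, and
$$e(\gamma,\chi)=1\qquad\text{if }k\equiv1\pmod4.\tag{5}$$

Suppose $a$ has order 4. Then $X=D$, and $a$ has order 4 in the dihedral group of order 8 of signed-permutation symmetries of the diagram $D_l\times D_l$. Since $\varphi$ commutes with $a$ and interchanges the factors, it acts there as $a^{\pm1}$. Thus $g$ commutes with $a$ there, and (1) forces $k\equiv1\pmod4$. So (5) completes this case.

### 6.3. Complex conjugation

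Now let $a$ have order 2. If $X=D$, then $m=0$ and $\varphi^2$ is trivial on $J$, so $4\mid d+1$. If $X=C$, then $d+1$ is odd.

Choose $\tilde s$ of 2-power order. The identity if $m=0$, or the sign change of the $\operatorname{GL}_1$ coordinate if $m=1$, inverts $s$, fixes $J$ pointwise and commutes with $\varphi$. So there is $\nu\in\operatorname{Irr}(\tilde G/G)$ of 2-power order such that
$$*:\tilde\chi'\longmapsto\nu\,\overline{\tilde\chi'}$$
fixes every character in $\mathcal E(\tilde G,\tilde s)$. By (5) and multiplicativity, it remains to show that $e(\sigma_{-1},\chi)=u_2$, where $\sigma_{-1}$ is complex conjugation.

**A block with cyclic defect.** By Zsigmondy's theorem there is a prime $\ell$ modulo which $q$ has order $4d$. Let $\mathbf L$ be a Levi subgroup for which the centraliser of $\tilde s$ has type $(q^{2d}+1)\times X_{l-d}(q^2)$, up to the remaining central torus, with the second factor twisted if $X=D$. Its Weyl group fixes $2d$ coordinates, on which Frobenius acts as a negative cycle.

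Let $\tilde\psi\in\mathcal E(\tilde L,\tilde s)$ have the cuspidal label of defect $d-1$. There are $2d$ ways to add a $d$-cohook to this symbol. One gives $\lambda$. The other $2d-1$ give distinct non-degenerate symbols of defect $|d-3|$. By Asai's formula and (F3),
$$R_{\tilde L}^{\tilde G}\tilde\psi=\sum_{j=1}^{2d}\epsilon_j\tilde\chi_j,\qquad\epsilon_j=\pm1 .$$

By [FS], the Brauer tree of the corresponding unipotent block of $X_l(q^2)$ is a line. Its exceptional vertex separates $\lambda$ from the other $2d-1$ characters. The signs alternate along this line, with the exceptional vertex counted, so
$$\textstyle\sum_j\epsilon_j=\pm2.\tag{6}$$

The group $D=Z(\tilde L)_\ell$ is cyclic, $C_{\tilde G}(D)=\tilde L$, and $N_{\tilde G}(D)/\tilde L$ is an $\ell'$-group. By the hook formula, the block $b$ of $\tilde\psi$ has defect group $D$. So $\tilde B=b^{\tilde G}$ has defect group $D$. It contains all the $\tilde\chi_j$, by Brauer's second main theorem and the character formula for Lusztig restriction (see [CE]).

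Let $t\in Z(\tilde{\mathbf L}^*)^F$ have order $\ell$. Its centraliser is $\tilde{\mathbf L}^*$, so $\vartheta=\pm R_{\tilde L}^{\tilde G}(\hat t\tilde\psi)$ is irreducible. Moreover $\zeta\vartheta\ne\vartheta$, since no element of $W_{\mathbf L}$ sends $\dot s$ to $-\dot s$.

On $\ell$-regular elements, $\vartheta=\pm\sum\epsilon_j\tilde\chi_j$, and the $\tilde\chi_j$ are linearly independent there [GH]. The only linear relation among the vertices of a Brauer tree is the alternating sum of all of them. Hence the vertices of the tree of $\tilde B$ are exactly the $\tilde\chi_j$ and $\vartheta$, and adjacent vertices have opposite signs in this relation.

The duality $*$ fixes every vertex and reverses the cyclic order of the edges at each vertex. So the tree is a line. If $\vartheta$ were an end, then $\sum\epsilon_j=0$, contrary to (6). Thus exactly two edges meet at $\vartheta$.

**Restriction to $G_\zeta=\ker\zeta$.** The character $\zeta$ fixes every $\tilde\chi_j$, and hence every edge. So each $\tilde\chi_j$ and each simple module splits into two on $G_\zeta$, whereas $\vartheta$ stays irreducible. It follows that $\tilde B$ covers a single block of $G_\zeta$, whose tree consists of two copies of the line glued at $\vartheta$.

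An element $x\in\tilde G\setminus G_\zeta$ moves every edge and preserves the cyclic order at $\vartheta$. So that order is
$$E_1,\ E_2,\ xE_1,\ xE_2 .$$
The duality $*$ preserves each pair $\{E_i,xE_i\}$ and reverses this order. It therefore fixes exactly one of $E_1,E_2$. So it fixes all characters on one pair of branches and moves all characters on the other pair. Hence $e(\sigma_{-1},\chi_j)$ takes both values $\pm1$ as $j$ varies.

By induction, the $2d-1$ characters of defect $|d-3|$ all have the same value, namely the value of $u_2$ for that defect. The cuspidal label must have the opposite value. Since $d+1\not\equiv2\pmod4$, exactly one of $d+1$ and $|d-3|$ is congruent to $3$, $4$ or $5$ modulo 8. So $e(\sigma_{-1},\chi)=u_2$.

This proves Proposition 5.1, hence Proposition 2.1 and Theorem A. ∎

## 7. Proof of Corollary B

Let $x_\alpha$ be the simple root coordinates on $\mathbf U_0$, and let $\psi_p$ be a non-trivial character of $\mathbb F_p$. The linear character
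$$v\longmapsto\psi_p\Big(\operatorname{Tr}_{\mathbb F_q/\mathbb F_p}\sum_\alpha x_\alpha(v)\Big)$$
of $U_0$ is non-degenerate and $E$-invariant.

The automorphism $\sigma$ acts on it by multiplying all the $x_\alpha$ by $k\in\mathbb F_p^\times$. This is conjugation by $\prod_{\alpha>0}\alpha^\vee(\sqrt k)$. Its class in $\Delta$ is $h$ if $k$ is a non-square in $\mathbb F_q$, and is trivial otherwise. So this class is $h_\sigma$.

The associated Gelfand–Graev character has exactly one constituent in each rational series [Bo06]. Taking Alvis–Curtis duals gives semisimple characters $\rho_s$ with $\gamma\rho_s=h_\sigma\rho_{\gamma s}$.

Choose one $O$ from each $\Gamma$-orbit and put $\chi_O=\pi(\rho_s)$. Theorem A gives the stated formula for $\gamma\in\Gamma_O$. The elements $h$ and $\delta$ are $E$-invariant of order at most 2, and $u(\gamma O)=u(O)$. So the formula consistently defines $\chi_{\gamma O}$ for all $\gamma\in\Gamma$.

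Finally, $\sigma$ fixes $\chi\in O$ exactly when it stabilises $O$ and $h_\sigma\delta_{O,\sigma}$ fixes $\chi$. Whenever $\delta\neq1$ we have $h\in\{1,\delta\}$. This gives the formula for $\mathbb Q(\chi)$. ∎

## References

* [Bo05] C. Bonnafé, Quasi-isolated elements in reductive groups, *Comm. Algebra* 33 (2005).
* [Bo06] C. Bonnafé, Sur les caractères des groupes réductifs finis à centre non connexe, *Astérisque* 306 (2006).
* [BDR] C. Bonnafé, J.-F. Dat, R. Rouquier, Derived categories and Deligne–Lusztig varieties II, *Ann. of Math.* 185 (2017).
* [BM] C. Bonnafé, J. Michel, Computational proof of the Mackey formula for $q>2$, *J. Algebra* 327 (2011).
* [BR] C. Bonnafé, R. Rouquier, Catégories dérivées et variétés de Deligne–Lusztig, *Publ. Math. IHÉS* 97 (2003).
* [CE] M. Cabanes, M. Enguehard, On blocks of finite reductive groups and twisted induction, *Adv. Math.* 145 (1999).
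* [CS13] M. Cabanes, B. Späth, Equivariance and extendibility in finite reductive groups with connected center, *Math. Z.* 275 (2013).
* [CS19] M. Cabanes, B. Späth, Descent equalities and the inductive McKay condition for types B and E, *Adv. Math.* 356 (2019).
* [DM] F. Digne, J. Michel, On Lusztig's parametrization of characters of finite groups of Lie type, *Astérisque* 181–182 (1990).
* [DuM] O. Dudas, G. Malle, Rationality of extended unipotent characters, i2m.univ-amu.fr/perso/olivier.dudas/src/unirat.pdf.
* [FS] P. Fong, B. Srinivasan, Brauer trees in classical groups, *J. Algebra* 131 (1990).
* [GH] M. Geck, G. Hiss, Basic sets of Brauer characters of finite groups of Lie type, *J. reine angew. Math.* 418 (1991).
* [GM] M. Geck, G. Malle, *The Character Theory of Finite Groups of Lie Type*, Cambridge University Press, 2020.
* [Lu88] G. Lusztig, On the representations of reductive groups with disconnected centre, *Astérisque* 168 (1988).
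* [Lu90] G. Lusztig, Green functions and character sheaves, *Ann. of Math.* 131 (1990).
* [Lu02] G. Lusztig, Rationality properties of unipotent representations, *J. Algebra* 258 (2002).
* [Ma08] G. Malle, Extensions of unipotent characters and the inductive McKay condition, *J. Algebra* 320 (2008).
* [Ma17] G. Malle, Cuspidal characters and automorphisms, *Adv. Math.* 320 (2017).
* [Ru] L. Ruhstorfer, The inductive Galois-McKay conjecture for groups of Lie type C, arXiv:2611.34497.
* [RSST] L. Ruhstorfer, A. A. Schaeffer Fry, B. Späth, J. Taylor, Towards the inductive McKay–Navarro condition for groups of Lie type, arXiv:2506.17123.
* [ST] A. A. Schaeffer Fry, J. Taylor, Galois automorphisms and classical groups, arXiv:2005.14088.
* [Sh] T. Shoji, Character sheaves and almost characters of reductive groups I, II, *Adv. Math.* 111 (1995).
* [Sp] B. Späth, Extensions of characters in type D and the inductive McKay condition, II, arXiv:2304.07373.
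* [SV] B. Srinivasan, C. R. Vinroot, Galois group action and Jordan decomposition of characters of finite reductive groups with connected center, arXiv:1808.07116.
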